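\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\F}{\mathcal F}

\title[Rota's theorem without symmetry]{Rota's theorem without symmetry\\ and martingale bounds in a general Gaussian context}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a semigroup $(T_t)$ of positive contractions on $L^p$, $1<p<\infty$, is bounded analytic if and only if it is the image of a martingale under a positive operator. This means that $T_t=PE_tJ$ on every bounded time interval, with uniform bounds, where the $E_t$ are nested conditional expectations and $P$ is positive. The powers of a positive contraction are characterized in the same way. It follows that a general, nonsymmetric Ornstein--Uhlenbeck semigroup satisfies exactly the same seminorm inequalities as martingales do, with constants that do not involve the dimension. We also show that each of these inequalities has a weak type $(1,1)$ counterpart.
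\end{abstract}

\maketitle

\section{Introduction}

Rota's theorem \cite{Rota} represents a symmetric Markov semigroup as the conditional expectation of a martingale. It explains why such semigroups obey the same pointwise estimates as martingales, and it underlies their maximal, variational, oscillation and jump inequalities \cite{Stein,JR,MSZ}. The purpose of this paper is to obtain a representation of this kind without symmetry, and to determine exactly when one exists.

Our guiding example is the Ornstein--Uhlenbeck semigroup
\begin{equation}\label{OU}
\HH_tf(x)=\int f(e^{tB}x-y)\,d\gamma_t(y),\qquad x\in\R^n,\quad t>0 .
\end{equation}
The real matrix $B$ has its spectrum in the open left half-plane, and $\gamma_t$ is the centered Gaussian measure with covariance
\[
Q_t=\int_0^te^{sB}Qe^{sB^*}\,ds,\qquad 0<t\le\infty,
\]
for some real positive definite matrix $Q$. The measure $\gamma_\infty$ is invariant, but in general $\HH_t$ is not self-adjoint on $L^2(\gamma_\infty)$, so Rota's theorem does not apply.

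For nonsymmetric semigroups, pointwise estimates have therefore been proved one at a time. Le Merdy and Xu \cite{LX1,LX2} obtained maximal, variational and oscillation inequalities for analytic semigroups of positive contractions, by comparison with ergodic averages. Casarino, Ciatti and Sj\"ogren \cite{CCS1,CCS2,CCS3} used the Mehler kernel to treat the jumps of $(\HH_t)$ and the endpoint $p=1$.

Our main result, Theorem \ref{main1}, says that the right substitute for symmetry is analyticity. Every bounded analytic semigroup of positive contractions has a martingale representation, and no other semigroup of positive contractions has one. A single positive operator carries the martingale to the semigroup, with no error term. Hence every seminorm inequality for martingales is inherited by the semigroup, whatever the form of the seminorm.

For $(\HH_t)$ we prove the converse implication and the weak type $(1,1)$ in Theorem \ref{main2}. The estimates of \cite{CCS1,CCS2,CCS3} for the full semigroup are special cases, and at the critical order $\varrho=2$ they can be sharpened. The supremum over the jump size may be taken inside the norm, and the quadratic variation fails to be bounded only by an iterated logarithm.

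There are two differences from Rota's theorem. The map from a function to its martingale is bounded on $L^p$, but we do not assert that it is positive. Also, for a general semigroup we construct the representation on bounded time intervals, with uniform constants; for $(\HH_t)$ it holds on all of $\R_+$. Our weak type $(1,1)$ constants, unlike the $L^p$ constants, depend on $n$.

The construction draws on several earlier ideas. We use Fendler's dilation \cite{F1,F2} and average along its orbits, as in the transference method \cite{CW}. Dyadic martingales were compared with ergodic averages, up to square function errors, in \cite{JKRW}. Exact kernels were obtained by averaging dyadic operators over scales in \cite{Pet}. Square functions were built into dilations to groups in \cite{FW,AFL}. Our martingale differences look only forward in time. Their average is thus a function of the generator, and analyticity allows us to divide by that function.

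\subsection*{Contents of the sections}
Section \ref{s:results} contains the definitions, the known facts and the main statements. Some tools are collected in Section \ref{s:prelim}, and Theorem \ref{main1} is proved in Section \ref{s:dil}. Sections \ref{s:Lp} and \ref{s:weak} deal with the strong and weak type parts of Theorem \ref{main2}. The critical order is discussed in Section \ref{s:crit}, and Section \ref{s:discr} treats the powers of a single operator.

\subsection*{Notation}
Throughout, $1<p<\infty$, the measure space $X$ is $\sigma$-finite, and functions are complex-valued. We write $a\lesssim b$ for $a\le Cb$, and $a\simeq b$ if also $b\lesssim a$. The constants $C<\infty$ and $c>0$ may depend on $p$ and on the semigroup, unless their dependence is displayed. A dot denotes the derivative in $t$, and $\Sigma_\theta=\{z\ne0:|\arg z|<\theta\}$.

\section{Dilations and martingale inequalities}\label{s:results}

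\subsection{Rota dilations}
Let $(S_t)_{t\in\mathcal I}$, $\mathcal I\subset\R_+$, be bounded operators on $L^p(X)$. A \emph{Rota dilation} of this family consists of a measure space $Y$, a probability space $\Omega$ with $\sigma$-algebras $\F_t$ that decrease in $t$, and bounded operators
\[
J:L^p(X)\to L^p(\Omega;L^p(Y)),\qquad P:L^p(\Omega;L^p(Y))\to L^p(X),
\]
such that $P$ is positive and
\[
S_t=PE_tJ,\qquad t\in\mathcal I .
\]
Here $E_t$ is the conditional expectation with respect to $\F_t$. We call $\|P\|\|J\|$ the \emph{cost} of the dilation. Each element of $L^p(\Omega;L^p(Y))$ lives on a $\sigma$-finite part of $Y$, so we may treat it as a function on $\Omega\times Y$ and use Fubini's theorem.

In Rota's theorem $P=J^*$, which forces $S_t$ to be self-adjoint.

\begin{theorem}\label{main1}
Let $T_t=e^{-tA}$ be a strongly continuous semigroup of positive contractions on $L^p(X)$. The following are equivalent.
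\begin{itemize}
\item[(i)] The semigroup is bounded analytic, that is, $K:=\sup_{t>0}\|tAT_t\|<\infty$.
\item[(ii)] For every $\tau<\infty$, the family $(T_t)_{0<t\le\tau}$ has a Rota dilation, with cost bounded independently of $\tau$.
\end{itemize}
The cost can then be bounded in terms of $p$ and $K$ only. If in addition $\int_1^\infty\|AT_t\|\,dt<\infty$, the whole family $(T_t)_{t>0}$ has a Rota dilation with such a bound.
\end{theorem}

\subsection{Seminorm inequalities}
Let $\Phi$ be any seminorm on $\C^{N+1}$. We denote by $m_p(\Phi)$ the least constant such that
\[
\|\Phi(M_0,\dots,M_N)\|_p\le m_p(\Phi)\,\|M_N\|_p
\]
for all martingales $(M_j)_0^N$. For $\mathbf t=(t_0,\dots,t_N)$ with $t_0>\dots>t_N>0$, we write $T_{\mathbf t}f=(T_{t_0}f,\dots,T_{t_N}f)$.

\begin{corollary}\label{transfer}
If $(T_t)$ satisfies the conditions of Theorem \ref{main1}, then for all $N$, $\Phi$ and $\mathbf t$
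\[
\|\Phi(T_{\mathbf t}f)\|_p\le C(p,K)\,m_p(\Phi)\,\|f\|_p .
\]
\end{corollary}

No symmetry or invariance is required of $\Phi$. It may, for instance, be an oscillation seminorm attached to a fixed partition.

We measure the asymmetry of $(\HH_t)$ by the operator norm
\[
\kappa=\|Q^{-1/2}(BQ_\infty-Q_\infty B^*)Q^{-1/2}\|.
\]

\begin{theorem}\label{main2}
The semigroup $(\HH_t)_{t>0}$ has a Rota dilation on $L^p(\gamma_\infty)$ of cost at most $C(p,\kappa)$. For every $N$ and every seminorm $\Phi$ on $\C^{N+1}$,
\begin{equation}\label{equiv}
m_p(\Phi)\le\sup_{\mathbf t}\ \sup_{\|f\|_{L^p(\gamma_\infty)}\le1}\|\Phi(\HH_{\mathbf t}f)\|_{L^p(\gamma_\infty)}\le C(p,\kappa)\,m_p(\Phi)
\end{equation}
and
\begin{equation}\label{weak}
\sup_{\mathbf t}\|\Phi(\HH_{\mathbf t}f)\|_{L^{1,\infty}(\gamma_\infty)}\le C(n,Q,B)\,m_2(\Phi)\,\|f\|_{L^1(\gamma_\infty)} .
\end{equation}
\end{theorem}

\subsection{The critical order}
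Let $y$ be a function on a subset of $\R$, and let $\varphi$ be convex and increasing, with $\varphi(0)=0$. The seminorm $\|y\|_{v(\varphi)}$ is the infimum of those $\lambda>0$ for which
\[
\sum_j\varphi\big(|y(s_j)-y(s_{j-1})|/\lambda\big)\le1
\]
for all finite increasing sequences $(s_j)$. When $\varphi(s)=s^\varrho$, this is the variation $\|y\|_{v(\varrho)}$. Further, $N_\lambda(y)$ is the supremum of those $k$ for which there are $s_0<\dots<s_k$ with all $|y(s_j)-y(s_{j-1})|>\lambda$. For an analytic semigroup, these quantities refer to the continuous version of $t\mapsto T_tf(x)$ on $\R_+$.

The following is known for $(\HH_t)$ and the measure $\gamma_\infty$.
\begin{enumerate}
\item The variation of order $\varrho>2$ is bounded on $L^p$ \cite{LX2} and of weak type $(1,1)$ \cite{CCS1}. Both statements fail for $\varrho=2$ \cite{CCS1}.
\item The oscillation of order $2$ is bounded on $L^p$ \cite{LX2} and of weak type $(1,1)$ \cite{CCS3}, uniformly in the partition.
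\item The operators $f\mapsto\lambda N_\lambda(\HH_tf)^{1/2}$ are bounded on $L^p$ \cite{CCS3} and of weak type $(1,1)$ \cite{CCS2}, uniformly in $\lambda$.
\end{enumerate}

To illustrate the two theorems, we combine them with properties of Brownian paths. Let
\[
\varphi_*(s)=\int_0^s\frac{u\,du}{\log\log(e^e+1/u)}\simeq\frac{s^2}{\log\log(e^e+1/s)},
\]
which is a convex version of Taylor's gauge \cite{Taylor}.

\begin{corollary}\label{crit}
If $(T_t)$ satisfies the conditions of Theorem \ref{main1}, the operators
\begin{equation}\label{twoops}
f\mapsto\sup_{\lambda>0}\lambda N_\lambda(T_tf)^{1/2}\qquad\text{and}\qquad f\mapsto\|T_tf\|_{v(\varphi_*)}
\end{equation}
are bounded on $L^p(X)$, with norm at most $C(p,K)$. For $T_t=\HH_t$ one has in addition:
\begin{itemize}
\item[(a)] Both operators are of weak type $(1,1)$.
\item[(b)] If $\varphi(s)/\varphi_*(s)\to\infty$ as $s\to0$, then $f\mapsto\|\HH_tf\|_{v(\varphi)}$ is not of weak type $(q,q)$ for any $1\le q<\infty$.
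\item[(c)] The $L^p$ norm of $f\mapsto\|\HH_tf\|_{v(\varrho)}$ has the exact order $\big(\log\frac1{\varrho-2}\big)^{1/2}$ as $\varrho\downarrow2$.
\end{itemize}
\end{corollary}

\section{Preliminaries}\label{s:prelim}

\subsection{Semigroups and martingales}
Let $T_t=e^{-tA}$ be a strongly continuous semigroup of positive contractions on $L^p(X)$. By Fendler's theorem \cite{F1,F2}, there exist a strongly continuous group $(U_s)_{s\in\R}$ of positive isometries on some space $L^p(Y)$ and positive contractions $J_0:L^p(X)\to L^p(Y)$ and $P_0:L^p(Y)\to L^p(X)$ such that
\begin{equation}\label{fendler}
T_s=P_0U_sJ_0,\qquad s\ge0 .
\end{equation}

Let $H_0^\infty(\Sigma_\theta)$ be the algebra of holomorphic functions on $\Sigma_\theta$ that are $O(\min(|z|,|z|^{-1})^\varepsilon)$ for some $\varepsilon>0$. If the semigroup is also bounded analytic, there is a $\theta<\pi/2$ for which the sectorial functional calculus satisfies
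\begin{equation}\label{calc}
\|g(A)\|\lesssim\sup_{\Sigma_\theta}|g|,\qquad g\in H_0^\infty(\Sigma_\theta);
\end{equation}
see \cite[Section 5]{KW} and \cite[Section 2]{LX1}.

We use Burkholder's inequality $\|\sum d_k\|_p\simeq\|(\sum|d_k|^2)^{1/2}\|_p$ for martingale differences. We also use Stein's inequality
\begin{equation}\label{stein}
\Big\|\Big(\sum|\E_kF_k|^2\Big)^{1/2}\Big\|_p\le C(p)\Big\|\Big(\sum|F_k|^2\Big)^{1/2}\Big\|_p ,
\end{equation}
valid for nested conditional expectations $\E_k$ and arbitrary functions $F_k$. Both can be found in \cite[Chapter IV]{Stein}.

\subsection{Two elementary dilations}

\begin{lemma}\label{sum}
If $(S_t)$ and $(S_t')$ have Rota dilations of costs $C$ and $C'$, then $(S_t+S'_t)$ has one of cost at most $C+C'$.
\end{lemma}

\begin{proof}
Normalize so that $\|J\|=C^{1/p}$ and $\|P\|=C^{1-1/p}$, and similarly for the second dilation. Take the disjoint union of $Y$ and $Y'$, and the product filtration on $\Omega\times\Omega'$. The operators $f\mapsto(Jf,J'f)$ and $(F,F')\mapsto P(\int_{\Omega'}F)+P'(\int_\Omega F')$ give a dilation of the sum. Their norms are at most $(C+C')^{1/p}$ and $(C+C')^{1-1/p}$.
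\end{proof}

\begin{lemma}\label{BV}
Let $S_t=S+\int_t^\infty R_s\,ds$, where $s\mapsto R_s$ is piecewise norm continuous and $V=\int_0^\infty\|R_s\|\,ds<\infty$. Then $(S_t)_{t>0}$ has a Rota dilation of cost at most $2(\|S\|+V)$.
\end{lemma}

\begin{proof}
We may assume $V>0$. Take $Y=X$. Let $s$ have distribution $\|R_s\|\,ds/V$, and let $\varepsilon$ be an independent random sign. Let $\F_t$ be generated by $s$ and $\varepsilon\chi_{\{s>t\}}$, and set
\[
Jf=Sf+\varepsilon V\frac{R_sf}{\|R_s\|},\qquad PF=\E[(1+\varepsilon)F].
\]
The effect of $E_t$ on $Jf$ is to replace $\varepsilon$ by $\varepsilon\chi_{\{s>t\}}$. Hence $PE_tJ=S_t$.
\end{proof}

\section{The construction of the dilation}\label{s:dil}

We first build dilations for a class of families that can be attached to any semigroup satisfying \eqref{fendler}. For $a>0$, let
\[
\mathcal A_a=\frac1a\int_0^aT_s\,ds,\qquad \Psi_a=\frac12\,\mathcal A_{2a}\mathcal A_a(I-T_a).
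\]

\begin{proposition}\label{core}
Let $(T_t)$ be a strongly continuous semigroup of positive contractions on $L^p(X)$. Let $(G_a)_{0<a\le\tau}$ be a piecewise norm continuous family of operators such that
\begin{equation}\label{sq}
\Big\|\Big(\sum_{k\ge0}|G_{2^{-k}b}f|^2\Big)^{1/2}\Big\|_p\le C_0\|f\|_p,\qquad \tau/2<b\le\tau .
\end{equation}
Let $\vartheta:(0,\tau]\to\R_+$ be nondecreasing, with $\vartheta(a)\to0$ as $a\to0$. Then the family
\[
S_t=\int_0^\tau\Big(1-\frac t{\vartheta(a)}\Big)_+\Psi_aG_a\,\frac{da}a,\qquad t>0,
\]
has a Rota dilation of cost at most $C(p)C_0$.
\end{proposition}

\begin{proof}
We take $Y$ from \eqref{fendler}, and let
\[
\Omega=(\tau/2,\tau]\times(0,1)\times[0,1),\qquad d\mathbb P(b,v,r)=\frac{db}{b\log2}\,dv\,dr .
\]
Write $a_k=2^{-k}b$. Let $\E_k$ denote averaging in $r$ over the dyadic intervals of length $2^{-k}$. On the four quarters of each such interval, from left to right, we define the functions $h_k$ and $w_k$ by
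\[
h_k=(-2,\,2,\,0,\,0),\qquad w_k=(0,\,0,\,2,\,2).
\]
The support of $w_k$ lies to the right of that of $h_k$ in each interval. This will allow us to apply \eqref{fendler}, which holds only for $s\ge0$.

\smallskip
\emph{The operator $J$.} For $f\in L^p(X)$ and $k\ge0$, define the $L^p(Y)$-valued functions
\[
F_k(b,r)=w_k(r)\,U_{4br}J_0G_{a_k}f,\qquad d_k=h_k\,\E_kF_k .
\]
Since $h_k$ has mean zero on both halves of each interval of length $2^{-k}$,
\begin{equation}\label{diff}
\E_{k+1}d_k=0\qquad\text{and}\qquad\E_{k+2}d_k=d_k .
\end{equation}
Thus the $d_k$ are martingale differences in $r$. Fix $b$. We apply Burkholder's inequality and \eqref{stein} in the variable $r$, and integrate over $Y$. With norms taken in $L^p([0,1)\times Y)$, this gives
\[
\Big\|\sum_kd_k\Big\|\le C(p)\Big\|\Big(\sum_k|\E_kF_k|^2\Big)^{1/2}\Big\|
\le C(p)\Big\|\Big(\sum_k|U_{4br}J_0G_{a_k}f|^2\Big)^{1/2}\Big\| .
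\]
For each $r$, the positive contraction $U_{4br}J_0$ is also a contraction on $\ell^2$-valued functions. By \eqref{sq}, the last expression is therefore at most $C(p)C_0\|f\|_p$. The same estimate applies to the tails of the series. By dominated convergence in $b$, the series
\[
Jf=(\log2)\sum_{k\ge0}d_k
\]
converges in $L^p(\Omega;L^p(Y))$, and $\|J\|\le C(p)C_0$.

\smallskip
\emph{The filtration.} For $t>0$, the set $\{k\ge0:v\vartheta(a_k)>t\}$ is a finite initial segment $\{0,\dots,k_t-1\}$, and $k_t=k_t(b,v)$ is nonincreasing in $t$. Let $\F_t$ be generated by $b$, $v$ and the first $k_t+1$ binary digits of $r$. These $\sigma$-algebras decrease in $t$, and \eqref{diff} shows that
\begin{equation}\label{EtJ}
E_tJf=(\log2)\sum_{k:\,v\vartheta(a_k)>t}d_k .
\end{equation}

\smallskip
\emph{The operator $P$.} We use the positive contraction
\[
PF=\int_\Omega P_0U_{-4br}F(b,v,r)\,d\mathbb P .
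\]
Fix $b$ and $k$, and write $a=a_k$. The map $r\mapsto4br$ sends each dyadic interval of length $2^{-k}$ to an interval of length $4a$. Let $s\in(0,4a)$ be the position of $4br$ in that interval. If $h_k(r)\ne0$, then $s<2a$, and \eqref{fendler} yields
\[
P_0U_{-4br}(\E_kF_k)(b,r)=\frac1{2a}\int_{2a}^{4a}P_0U_{s'-s}J_0G_af\,ds'=\mathcal A_{2a}T_{2a-s}G_af .
\]
This expression is the same in all the intervals. Multiplying by $h_k$ and averaging, we get
\[
\int_0^1P_0U_{-4br}d_k\,dr=\frac1{2a}\Big(\int_a^{2a}-\int_0^a\Big)\mathcal A_{2a}T_{2a-s}G_af\,ds=\Psi_aG_af .
\]
Now apply $P$ to \eqref{EtJ} and integrate in $r$ and $v$. The result is
\[
PE_tJf=\int_{\tau/2}^\tau\sum_{k\ge0}\Big(1-\frac t{\vartheta(a_k)}\Big)_+\Psi_{a_k}G_{a_k}f\,\frac{db}b=S_tf .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Assume (i). Taylor's formula gives
\begin{equation}\label{taylor}
T_t=T_\tau+(\tau-t)AT_\tau+\int_0^\tau\Big(1-\frac ta\Big)_+(aA)^2T_a\,\frac{da}a,\qquad0<t\le\tau .
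\end{equation}
Lemma \ref{BV}, with $S=T_\tau$ and $R_s=AT_\tau\chi_{\{s<\tau\}}$, provides a dilation of the first two terms of cost at most $2(1+K)$.

To handle the integral, observe that $\Psi_a=\psi(aA)$, where
\begin{equation}\label{psi}
\psi(z)=\frac{(1-e^{-2z})(1-e^{-z})^2}{4z^2}.
\end{equation}
Take $\theta<\pi/2$ as in \eqref{calc}. Since $|1-e^{-z}|\ge1-e^{-\operatorname{Re}z}$, we have $|1-e^{-z}|\simeq\min(|z|,1)$ in $\Sigma_\theta$. Hence
\begin{equation}\label{psisize}
|\psi(z)|\simeq|z|(1+|z|)^{-3},\qquad z\in\Sigma_\theta .
\end{equation}
The function $g(z)=z^2e^{-z}/\psi(z)$ thus satisfies $|g(z)|\lesssim|z|e^{-c|z|}$ in $\Sigma_\theta$. The decay at $0$ is the reason for expanding to second order in \eqref{taylor}. Let $G_a=g(aA)$, so that $\Psi_aG_a=(aA)^2T_a$.

The sum $\sum_k|g(2^{-k}bz)|$ is bounded uniformly in $b>0$ and $z\in\Sigma_\theta$. By \eqref{calc}, all finite sums $\sum_k\pm G_{2^{-k}b}$ are uniformly bounded on $L^p$. Averaging over the signs and using Khinchine's inequality, we obtain \eqref{sq} with $C_0$ independent of $\tau$. Proposition \ref{core} with $\vartheta(a)=a$ and Lemma \ref{sum} now give (ii).

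Suppose that the cost could not be bounded in terms of $p$ and $K$. There would be a sequence of semigroups satisfying (i) with a common bound $K$, for which the best bounds in (ii) tend to infinity. Their $\ell^p$ direct sum is a strongly continuous semigroup of positive contractions and satisfies (i), hence (ii). Each summand is obtained from the direct sum by composing on both sides with positive contractions. It therefore inherits the same bound in (ii), a contradiction.

Next, assume $\int_1^\infty\|AT_s\|\,ds<\infty$, and choose $\tau$ so that $\int_\tau^\infty\|AT_s\|\,ds\le1$. Setting $\F_t=\F_\tau$ for $t>\tau$, we get a dilation of $(T_{\min(t,\tau)})_{t>0}$. The difference
\[
T_t-T_{\min(t,\tau)}=-\int_\tau^\infty AT_s\,ds+\int_t^\infty AT_s\,\chi_{\{s>\tau\}}\,ds
\]
has a dilation of cost at most $4$ by Lemma \ref{BV}. Lemma \ref{sum} then gives the last assertion of the theorem.

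Finally, assume (ii). Let $t_0>\dots>t_N>0$ and $|c_j|=1$. By Burkholder's inequality, the operators
\[
\sum_jc_j(T_{t_j}-T_{t_{j-1}})=P\sum_jc_j(E_{t_j}-E_{t_{j-1}})J
\]
are uniformly bounded. So for $f$ in the domain of $A$ and $f'\in L^{p'}(X)$,
\begin{equation}\label{weakBV}
\int_0^\infty|\langle AT_tf,f'\rangle|\,dt\lesssim\|f\|_p\|f'\|_{p'} .
\end{equation}
For $\operatorname{Re}\lambda>0$ we have $A(\lambda+A)^{-1}f=\int_0^\infty e^{-\lambda t}AT_tf\,dt$. Thus \eqref{weakBV} shows that $\lambda(\lambda+A)^{-1}=I-A(\lambda+A)^{-1}$ is uniformly bounded in the right half-plane. This is equivalent to (i); see \cite[Section 3.7]{ABHN}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{transfer}]
Take a dilation on $(0,t_0]$. The seminorm $\Phi$ is the supremum of the moduli of countably many linear forms, and $|PF|\le P|F|$. Therefore
\[
\Phi(T_{\mathbf t}f)\le P\,\Phi(E_{t_0}Jf,\dots,E_{t_N}Jf)\qquad\text{a.e.}
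\]
At almost every point of $Y$, the sequence $(E_{t_j}Jf)_0^N$ is a martingale on $\Omega$. The right-hand side thus has norm at most $\|P\|\,m_p(\Phi)\,\|Jf\|_p$.
\end{proof}

\section{The strong type $(p,p)$ in the Gaussian setting}\label{s:Lp}

The generator of $(\HH_t)$ is $-A=\frac12\operatorname{tr}(Q\nabla^2)+\langle Bx,\nabla\rangle$, and $BQ_\infty+Q_\infty B^*=-Q$. For polynomials $f$, which form a core, an integration by parts gives
\[
\int Af\,\bar f\,d\gamma_\infty=\frac12\int\big\langle(Q+BQ_\infty-Q_\infty B^*)\nabla f,\nabla f\big\rangle\,d\gamma_\infty .
\]
The real part is $\frac12\int|Q^{1/2}\nabla f|^2d\gamma_\infty$, and the imaginary part is at most $\kappa$ times as large. Hence the semigroup extends to an analytic family of contractions of $L^2(\gamma_\infty)$ in the sector $\Sigma_\omega$, where $\omega=\pi/2-\arctan\kappa$. For real times it is contractive on $L^1$ and $L^\infty$. By Stein's interpolation theorem, it is analytic and contractive on $L^p(\gamma_\infty)$ in the sector of half-angle $\omega(1-|1-2/p|)$. Cauchy's estimate then yields $K\le C(p,\kappa)$.

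Let $\Pi f=\int f\,d\gamma_\infty$. The Gaussian Poincar\'e inequality shows that $\|\HH_t-\Pi\|$ decays exponentially on $L^2(\gamma_\infty)$, and by interpolation also on $L^p(\gamma_\infty)$. Since $A\HH_t=A\HH_1(\HH_{t-1}-\Pi)$, we get $\int_1^\infty\|A\HH_t\|\,dt<\infty$.

Theorem \ref{main1} and Corollary \ref{transfer} now give the dilation in Theorem \ref{main2} and the upper bound in \eqref{equiv}. The lower bound is contained in the next proposition. Its proof uses rapidly increasing frequencies, as in \cite{Bou}; compare the Rademacher construction in \cite[Section 7]{CCS3}.

\begin{proposition}\label{converse}
Let $1\le q<\infty$. If the operators $f\mapsto\Phi(\HH_{\mathbf t}f)$ satisfy a strong or weak type $(q,q)$ inequality uniformly in $\mathbf t$, then so does $M_N\mapsto\Phi(M_0,\dots,M_N)$ for all martingales, with the same constant.
\end{proposition}

\begin{proof}
Using successive conditional distributions, one can realize any martingale in law on the torus $(\R/2\pi\mathbb Z)^{N+1}$, as $M_j=\E[F\mid\theta_0,\dots,\theta_j]$. By density we may assume that $F$ is a trigonometric polynomial. For large integers $k$, let
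\[
\Theta_k(x)=(kx_1,k^2x_1,\dots,k^{N+1}x_1),\qquad f_k=F\circ\Theta_k,\qquad t_j=k^{-2j-3}.
\]
A nonconstant character whose last variable is $\theta_l$ becomes $e^{i\xi x_1}$, with $|\xi|$ of order $k^{l+1}$. In particular, the law of $\Theta_k$ under $\gamma_\infty$ tends to Haar measure as $k\to\infty$. By \eqref{OU}, the operator $\HH_t$ maps $e^{i\xi x_1}$ to
\[
\exp\Big(i\xi(e^{tB}x)_1-\frac12\xi^2(Q_t)_{11}\Big).
\]
Now $\xi^2t_j\to0$ if $l\le j$, whereas $\xi^2t_j\to\infty$ if $l>j$. Hence $\HH_{t_j}f_k-M_j\circ\Theta_k\to0$ pointwise. The uniformly bounded vectors $(f_k,\HH_{\mathbf t}f_k)$ therefore converge in law to $(M_N,M_0,\dots,M_N)$. Both kinds of inequality pass to the limit.
\end{proof}

\section{The weak type $(1,1)$}\label{s:weak}

We prove \eqref{weak} by means of a Calder\'on--Zygmund decomposition in which the bad part produces paths of bounded variation.

\begin{proposition}\label{CZ}
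Given $f\in L^1(\gamma_\infty)$ and $\alpha>0$, one can write $f=g+b$, where $|g|\lesssim\alpha$,
\[
\|g\|_{L^1(\gamma_\infty)}+\|b\|_{L^1(\gamma_\infty)}\lesssim\|f\|_{L^1(\gamma_\infty)},
\]
and
\[
\gamma_\infty\{x:\|\HH_tb(x)\|_{v(1)}>\alpha\}\lesssim\alpha^{-1}\|f\|_{L^1(\gamma_\infty)} .
\]
\end{proposition}

Let $k_t(x,u)$ be the density of $\gamma_t$ at $e^{tB}x-u$. This is the kernel of $\HH_t$ with respect to Lebesgue measure. We use the smooth cutoff $\eta(x,u)\in[0,1]$ of \cite{CCS1,CCS3}. On its support,
\begin{equation}\label{eta}
|x-u|\lesssim(1+|u|)^{-1},\qquad|\nabla_u\eta|\lesssim1+|u| .
\end{equation}
Let $\HH_t^{\rm loc}$ have the kernel $L_t=k_t\eta$, and let $\HH_t^{\rm glob}=\HH_t-\HH_t^{\rm loc}$. We quote the following result from \cite[Theorems 4.3 and 6.1]{CCS1}; see also \cite[Section 6]{CCS3}.
\begin{itemize}
\item[(G)] The $v(1)$ seminorms of $\HH_tf$ on $[1,\infty)$ and of $\HH_t^{\rm glob}f$ on $(0,1]$ define operators of weak type $(1,1)$ for $\gamma_\infty$.
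\end{itemize}
The local estimate below is of the kind used in \cite{CCS1}, and we include its proof.

\begin{lemma}\label{kernel}
For $x\ne u$, one has $\int_0^1|\nabla_u\dot L_t(x,u)|\,dt\lesssim|x-u|^{-n-1}$.
\end{lemma}

\begin{proof}
Let $0<t\le1$ and $z=e^{tB}x-u$. The eigenvalues of $Q_t$ are comparable to $t$, and $\|\dot Q_t\|\lesssim1$, $|\dot z|\lesssim|x|$. Differentiating the Gaussian, we find
\[
|\nabla_u^j\dot k_t|\lesssim t^{-(n+j)/2}\Big(\frac1t+\frac{|x|}{\sqrt t}\Big)e^{-c|z|^2/t},\qquad j=0,1 .
\]
The matrices $(e^{tB}-I)/t$ are invertible and tend to $B$ as $t\to0$, so $|e^{tB}x-x|\simeq t|x|$. On the support of $\eta$ we have $|x||x-u|\lesssim1$, and thus
\[
|z|^2\ge|x-u|^2+ct^2|x|^2-Ct .
\]
Since $\sqrt t\,|x|\,e^{-ct|x|^2}\lesssim1$, it follows that $|\nabla_u^j\dot k_t|\lesssim t^{-(n+j)/2-1}e^{-c|x-u|^2/t}$ there. The integral of this in $t$ is at most $C|x-u|^{-n-j}$. It remains to note that $|\nabla_u\eta|\lesssim|x-u|^{-1}$ by \eqref{eta}.
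\end{proof}

\begin{proof}[Proof of Proposition \ref{CZ}]
Partition $\R^n$ into the maximal dyadic cubes $\Delta$ whose side satisfies $\ell(\Delta)\sup_{u\in\Delta}(1+|u|)\le1$. Then $\ell(\Delta)\simeq(1+|u|)^{-1}$ for $u\in\Delta$. By \eqref{eta}, we can fix $C_1\ge4\sqrt n$ so that $\eta(x,u)=0$ when $u\in\Delta$ and $x\notin C_1\Delta$. The density of $\gamma_\infty$ varies by at most a bounded factor on each $C_1\Delta$.

Consider the maximal dyadic cubes $S$ which are contained in some $\Delta$ and on which the Lebesgue mean of $|f|$ exceeds $\alpha$. If $S=\Delta$, let $b_S=f\chi_S$. Otherwise let $b_S=(f-f_S)\chi_S$, where the Lebesgue mean $f_S$ satisfies $|f_S|\le2^n\alpha$. Set $b=\sum b_S$ and $g=f-b$. Then $|g|\le2^n\alpha$ a.e., and
\[
\sum_S\|b_S\|_{L^1(\gamma_\infty)}+\alpha\sum_S\gamma_\infty(C_1S)\lesssim\|f\|_{L^1(\gamma_\infty)} .
\]
By (G), applied to $b$, it is enough to estimate the $v(1)$ seminorm of $\HH_t^{\rm loc}b$ on $(0,1]$, outside $\bigcup C_1S$.

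Let $x\notin C_1S$. If $S=\Delta$, then $\HH^{\rm loc}_tb_S(x)=0$. If $S\subsetneq\Delta$ and $u_S$ is the center of $S$, the cancellation of $b_S$ and Lemma \ref{kernel} give
\begin{align*}
\|\HH_t^{\rm loc}b_S(x)\|_{v(1)}&\le\int_S\int_0^1|\dot L_t(x,u)-\dot L_t(x,u_S)|\,dt\,|b_S(u)|\,du\\
&\lesssim\frac{\ell(S)\,\chi_{C_1\Delta}(x)}{|x-u_S|^{n+1}}\int|b_S|\,du .
\end{align*}
The $\gamma_\infty$-integral of the last expression outside $C_1S$ is at most $C\|b_S\|_{L^1(\gamma_\infty)}$. We sum over $S$ and apply Chebyshev's inequality.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main2}]
We may assume $m_2(\Phi)=1$. Any vector $(0,\dots,0,1,\dots,1)$ multiplied by a random sign is a martingale, so $\Phi$ is at most $1$ on such vectors. Consequently,
\[
\Phi(y)\le|y_0|+\sum_{j=1}^N|y_j-y_{j-1}|,\qquad y\in\C^{N+1}.
\]
With $g$ and $b$ from Proposition \ref{CZ}, we get
\[
\Phi(\HH_{\mathbf t}f)\le\Phi(\HH_{\mathbf t}g)+|\HH_{t_0}b|+\|\HH_tb\|_{v(1)} .
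\]
Each term exceeds $\alpha$ only on a set of measure at most $C\alpha^{-1}\|f\|_{L^1(\gamma_\infty)}$. For the first, use \eqref{equiv} with $p=2$ and $\|g\|^2_{L^2(\gamma_\infty)}\lesssim\alpha\|f\|_{L^1(\gamma_\infty)}$. For the second, use that $\HH_{t_0}$ is a contraction on $L^1(\gamma_\infty)$. The third is covered by Proposition \ref{CZ}. This proves \eqref{weak}.
\end{proof}

\section{Jumps and variation at the critical order}\label{s:crit}

Define the seminorm
\[
\|y\|_w=\sup\,k^{-1/2}\sum_{j=1}^k|y(s_j)-y(s_{j-1})|,
\]
where the supremum is over all $k\ge1$ and $s_0<\dots<s_k$. Clearly $\lambda N_\lambda(y)^{1/2}\le\|y\|_w$ for every $\lambda>0$.

Let $W$ be a real Brownian motion. Taylor \cite{Taylor} proved that the supremum of $\sum\varphi_*(|W_{s_j}-W_{s_{j-1}}|)$ over the partitions of $[0,1]$ of mesh less than $\delta$ tends a.s.\ to a finite positive constant as $\delta\to0$. On $[0,1]$ we therefore have $\|W\|_{v(\varphi_*)}<\infty$ a.s., whereas $\|W\|_{v(\varphi)}=\infty$ a.s.\ if $\varphi/\varphi_*\to\infty$ at $0$.

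The required martingale bounds follow by the classical method of embedding in Brownian motion; see \cite{Monroe,Lep}.

\begin{lemma}\label{mart}
If $\Phi$ is $\|\cdot\|_w$ or $\|\cdot\|_{v(\varphi_*)}$ on $\C^{N+1}$, then $m_p(\Phi)\le C(p)$ for all $N$.
\end{lemma}

\begin{proof}
We first verify that $\|W\|_w<\infty$ a.s.\ on $[0,1]$. Let $\nu_k$ be the number of successive displacements of size $k^{-1/2}$ that $W$ completes by time $1$. The path stays within $k^{-1/2}$ of a step function with $\nu_k$ jumps of that size. Hence $\|W\|_w\le2+\sup_k\nu_k/k$. The displacements take independent times distributed as $\zeta/k$, where $\zeta$ is the exit time from $(-1,1)$. Thus
\[
\mathbb P(\nu_k\ge Ck)\le e^k(\E e^{-\zeta})^{Ck},
\]
which is summable in $k$ if $C$ is large. The Borel--Cantelli lemma gives the claim. By Fernique's theorem, $\Phi(W|_{[0,1]})$ then has moments of all orders, for both choices of $\Phi$.

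It suffices to consider real, bounded martingales with $M_0=0$. Apply Skorokhod's embedding successively to the conditional laws of the increments. This gives stopping times $0=\sigma_0\le\dots\le\sigma_N=\sigma$ such that $(W_{\sigma_j})$ has the law of $(M_j)$ and $W$ is bounded on $[0,\sigma]$. The Burkholder--Davis--Gundy and Doob inequalities yield $\E\sigma^{p/2}\lesssim\E|M_N|^p$.

For $l\in\mathbb Z$, write $\Phi(W|_{[2^l,2^{l+1}]})=2^{l/2}\xi_l$. The variable $\xi_l$ has the law of $\Phi(W|_{[0,1]})$ and is independent of the event $\{\sigma>2^l\}$. Splitting the path at the times $2^l$, we obtain
\[
\Phi\big((W_{\sigma_j})_j\big)\le\sum_{2^l<\sigma}2^{l/2}\xi_l\lesssim\sigma^{1/4}\Big(\sum_{2^l<\sigma}2^{lp/2}\xi_l^{2p}\Big)^{1/(2p)} .
\]
By the Cauchy--Schwarz inequality, the $p$-th moment of this is at most
\[
C\,(\E\sigma^{p/2})^{1/2}\Big(\sum_l2^{lp/2}\,\mathbb P(\sigma>2^l)\Big)^{1/2}\lesssim\E\sigma^{p/2}.\qedhere
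\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{crit}]
For finite sets of times, the $L^p$ bounds for the operators \eqref{twoops} follow from Lemma \ref{mart} and Corollary \ref{transfer}. Item (a) follows in the same way from \eqref{weak}. Continuity in $t$ and monotone convergence remove the restriction to finite sets.

Suppose that (b) fails. Apply Proposition \ref{converse} to the martingales $(W_{j/N})_{j=0}^N$, with $N=2^l$, and let $l\to\infty$. It follows that $\|W\|_{v(\varphi)}<\infty$ a.s.\ on $[0,1]$, which contradicts Taylor's theorem.

For (c), let $2<\varrho<5/2$. If $\|y\|_{v(\varphi_*)}\le1$, the increments of $y$ are bounded by an absolute constant. For such $s>0$, one has
\[
s^{\varrho-2}\log\log(e^e+1/s)\lesssim\log\frac1{\varrho-2}.
\]
Hence $\|y\|_{v(\varrho)}\lesssim\big(\log\frac1{\varrho-2}\big)^{1/2}\|y\|_{v(\varphi_*)}$ for all $y$, and the upper bound follows.

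For the lower bound, we use Qian's theorem \cite{Qian}: the $v(2)$ seminorm of $(W_{j/N})_{j=0}^N$ exceeds $c(\log\log N)^{1/2}$ with probability tending to $1$. By H\"older's inequality, this seminorm is at most $N^{1/2-1/\varrho}$ times the $v(\varrho)$ seminorm. Choose $N=\lfloor e^{1/(\varrho-2)}\rfloor$, so that this factor is bounded, and apply Proposition \ref{converse}.
\end{proof}

\section{Moving from continuous to discrete time}\label{s:discr}

A contraction $T$ is a \emph{Ritt operator} if $\sup_jj\|T^j-T^{j+1}\|<\infty$. Equivalently, $(\lambda-1)(\lambda-T)^{-1}$ is uniformly bounded for $|\lambda|>1$; see \cite{LM}.

\begin{theorem}\label{main3}
A positive contraction $T$ on $L^p(X)$ is a Ritt operator if and only if the families $(T^j)_{1\le j\le\tau}$, $\tau=1,2,\dots$, have Rota dilations of uniformly bounded cost.
\end{theorem}

\begin{proof}
Let $T$ be a Ritt operator and $A=I-T$. Then $e^{-tA}=e^{-t}e^{tT}$ is a semigroup of positive contractions, and we shall apply Proposition \ref{core} to it. Summation by parts gives, for $1\le j\le\tau$,
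\[
T^j=T^\tau+(\tau-j)AT^\tau+\sum_{l=j+1}^\tau(l-j)A^2T^{l-1}.
\]
Lemma \ref{BV} takes care of the first two terms. The sum equals
\begin{equation}\label{discr}
\int_1^\tau\Big(1-\frac j{\lceil a\rceil}\Big)_+\Psi_a\,g_a(T)\,\frac{da}a,
\qquad g_a(\zeta)=\frac{a\lceil a\rceil(1-\zeta)^2\zeta^{\lceil a\rceil-1}}{\psi(a(1-\zeta))},
\end{equation}
with $\psi$ as in \eqref{psi}.

Let $D_\theta$ be the convex hull of $1$ and the disc $\{|\zeta|\le\sin\theta\}$. Since $T$ is a positive Ritt contraction, there is a $\theta<\pi/2$ such that $D_\theta$ contains the spectrum of $T$ and $\|q(T)\|\lesssim\sup_{D_\theta}|q|$ for all polynomials $q$; see \cite[Section 8]{LM}. By Runge's theorem, this estimate extends to functions holomorphic near $D_\theta$. The $g_a$ are such functions.

For $\zeta\in D_\theta$ and $z=1-\zeta$, we have $z\in\overline{\Sigma}_\theta$ and $|\zeta|\le e^{-c|z|}$. Then \eqref{psisize} shows that $|g_a(\zeta)|\lesssim a|z|e^{-ca|z|}$ for $a>1$. Define
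\[
G_a=g_a(T),\ \ \vartheta(a)=\lceil a\rceil\quad\text{for }a>1,\qquad G_a=0,\ \ \vartheta(a)=a\quad\text{for }a\le1 .
\]
As in Section \ref{s:dil}, Khinchine's inequality gives \eqref{sq} uniformly in $\tau$. Proposition \ref{core} now provides a dilation of \eqref{discr}, and Lemma \ref{sum} completes this direction.

Conversely, suppose that the dilations exist. The argument for \eqref{weakBV} gives
\[
\sum_{j\ge0}|\langle(T^j-T^{j+1})f,f'\rangle|\lesssim\|f\|_p\|f'\|_{p'} .
\]
Hence $(\lambda-1)(\lambda-T)^{-1}=I-\sum_{j\ge0}\lambda^{-j-1}(T^j-T^{j+1})$ is uniformly bounded for $|\lambda|>1$.
\end{proof}

In particular, Corollary \ref{transfer} and the $L^p$ bounds for the operators \eqref{twoops} hold for the powers of every positive Ritt contraction, with constants depending on $p$ and $T$.

\end{document}
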